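\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\ul}{\underline}
\newcommand{\SBim}{\mathbb{S}\mathrm{Bim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\grk}{grk}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{applemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

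\title{The Hodge theory of Lusztig--Vogan categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of Soergel's conjecture, the hard Lefschetz theorem and the Hodge--Riemann relations for the Lusztig--Vogan category of any Coxeter group and any finite reflection subgroup, in equal or unequal rank. Each of these categories therefore gives a Hecke module with a canonical basis and a $W$-graph with non-negative weights, whether or not it comes from a real group. The proof uses a convexity argument in place of the weak Lefschetz theorem. For the trivial subgroup it is a new proof of the theorem of Elias and Williamson.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $G$ be a connected complex reductive group and $K$ the identity component of the fixed points of an involution $\theta$. The $K$-equivariant sheaves on the flag variety give a module over the Hecke algebra, whose canonical basis governs the irreducible characters of the corresponding real group \cite{LV}. Larson and Romanov \cite{LR} described the sheaves in the trivial block as bimodules over two polynomial rings; see also \cite{BV}. Their category can be written down from a subspace of the Cartan subalgebra and a subgroup of the Weyl group. They suggested that it might therefore produce ``exotic'' Lusztig--Vogan modules for Coxeter groups which have no flag variety.

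The exotic categories are easy to define. However, for a real group the self-duality of the indecomposable objects, the absence of morphisms of negative degree and the $W$-graph are all obtained from the decomposition theorem, and in general there is no variety to which that theorem could be applied. Dunmore, Romanov and Zhang \cite{DRZ} recently began an algebraic study. They treat the real groups of equal rank two and give an algorithm for computing further examples, and they point out that the structure of the exotic categories is unknown.

For Soergel bimodules themselves, the corresponding problem is Soergel's conjecture, which was proved by Elias and Williamson \cite{EW}. In this paper we solve it for all Lusztig--Vogan categories.

\subsection{Lusztig--Vogan categories}\label{sec: intro categories}
Let $(W,S)$ be a Coxeter system, $\mf h$ a real realization as in Section~\ref{sec: Coxeter}, and $C\subset\mf h$ the open fundamental chamber. Set $R=\Sym(\mf h^*)$, with $\mf h^*$ in degree $2$, and let $\SBim$ be the category of Soergel bimodules.

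\begin{definition}
A \emph{Lusztig--Vogan datum} is a pair $(\mf a,W_K)$, where $\mf a\subseteq\mf h$ is a linear subspace meeting $C$, and $W_K\subseteq W$ is a finite subgroup which preserves $\mf a$ and acts on it as a group generated by reflections.
\end{definition}

Put $P=\Sym(\mf a^*)$ and $P^K=P^{W_K}$, and let $\phi\colon R\to P$ be restriction. Let $\mc X$ be the set of $x\in W$ such that $xC$ meets $\mf a$. For $x\in\mc X$, the \emph{standard bimodule} $P_x$ is $P$, with $g\in R$ acting on the right by $\phi(xg)$. The \emph{Lusztig--Vogan category}
\[
\mc N=\langle P_x\otimes_R\SBim\mid x\in\mc X\rangle_{\oplus,\ominus,(1)}
\]
is the full subcategory of graded $(P^K,R)$-bimodules generated by the indicated objects under sums, summands and shifts. Finiteness of $W_K$ is what makes these bimodules finitely generated on the left. The definition includes the following cases.
\begin{enumerate}[label=(\roman*)]
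\item If $\mf a=\mf h$ and $W_K$ is any finite reflection subgroup, then $\mc N$ is the equal rank category of \cite{DRZ}. For $W_K=1$ it contains $\SBim$.
\item If $\mf a=\mf h^\theta$ for an involution $\theta$ of the realization, then $\mc X=W^\theta$. When $W_K$ is the Weyl group of $K$, we get the category $\mc N^0_{LV}$ of \cite{LR} with real coefficients. Any other finite reflection subgroup of $W^\theta$, for any Coxeter group $W$, is also allowed.
\end{enumerate}

Objects of $\mc N$ are free over $P^K$. We write $\DD M=\Hom^\bullet_{P^K}(M,P^K)$ and $\overline M=M/P^K_+M$. Our main result is the following.

\begin{theorem}\label{thm: main}
Let $(\mf a,W_K)$ be any Lusztig--Vogan datum.
\begin{enumerate}
\item Every indecomposable object of $\mc N$ has a unique shift $M$ with $M\simeq\DD M$.
\item If $M$ and $M'$ are self-dual and indecomposable, then $\Hom^d(M,M')=0$ for $d<0$, and every non-zero element of $\Hom^0(M,M')$ is an isomorphism.
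\item Every self-dual indecomposable $M$ carries a perfect symmetric $P^K$-bilinear form of degree $0$, for which the right action is self-adjoint, such that $\overline M$ satisfies hard Lefschetz and the Hodge--Riemann relations for every dominant $\rho\in\mf h^*$.
\end{enumerate}
\end{theorem}

The terms in (3) are recalled in Section~\ref{sec: polarized bimodules}. For Soergel bimodules, (2) is equivalent to Soergel's conjecture. Our proof does not use \cite{EW}.

\subsection{Application: Exotic Lusztig--Vogan modules}
Let $\mc B$ be the set of isomorphism classes of self-dual indecomposable objects. By Theorem~\ref{thm: main}, it is a basis of the Hecke module $[\mc N]_\oplus$, and $\End^0(M)$ is a real division algebra for $M\in\mc B$. Put $d_M=\dim\End^0(M)$ and $\mu(M,M')=\dim\Hom^1(M,M')$. Call $s\in S$ a \emph{descent} of $M$ if $M\otimes_RB_s\simeq M(1)\oplus M(-1)$.

\begin{theorem}\label{thm: W-graph}
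The function $\mu$ is symmetric. If $s$ is not a descent of $M\in\mc B$, then
\[
M\otimes_RB_s\simeq\bigoplus_{M'\in\mc B,\ s\text{ a descent of }M'}(M')^{\oplus\,\mu(M,M')/d_{M'}}.
\]
\end{theorem}

Thus $[\mc N]_\oplus$ is given by a $W$-graph with non-negative integer weights. We also prove that morphism spaces in $\mc N$ are free over $P^K$, with graded ranks given by a formula in the Hecke algebra (Theorem~\ref{thm: hom}). This yields a presentation of the submodule generated by the standard bimodules (Corollary~\ref{cor: presentation}). In Example~\ref{ex: dihedral} we use these results to count the indecomposable objects for a dihedral analogue of $SL_3(\R)$.

\subsection{A deformation approach}
Elias and Williamson obtain hard Lefschetz by factoring the Lefschetz operator through a Rouquier complex, which requires certain coefficients to be positive. In our setting these coefficients can be negative, because the simple reflections of $W_K$ need not be simple in $W$. We argue differently.

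We specialize a Bott--Samelson object at a point $\gamma\in C\cap\mf a$. This gives a filtered vector space $(V,F)$ with a form $Q$. We call an operator $L$ \emph{ample} if, for every $t>0$, the form $Q(\cdot,e^{tL}\cdot)$ has alternating signs along the filtration. The key observation is that for ample $L$ the function
\[
t^{-\kappa}\prod_k\bigl|\det Q(\cdot,e^{tL}\cdot)|_{F_k}\bigr|
\]
is log-convex, where $\kappa$ is exactly the order of vanishing at $t=0$ forced by Poincar\'e duality. So, as $L$ varies, ampleness can only be lost at $t=\infty$. The behaviour there is controlled by the Bruhat order. This proves ampleness on a cone whose closure contains the dominant weights, and a degeneration to the boundary of the cone gives Theorem~\ref{thm: main}.

\subsection{Relation to earlier results}
For real groups, Theorem~\ref{thm: main} follows from the geometry of $K$-orbits through the equivalences of \cite{LR,BV}. For Soergel bimodules it is \cite{EW}. If $\mf a=\mf h$ and $W_K$ is a standard parabolic subgroup, the objects generated by $P_1$ are singular Soergel bimodules, whose Hodge theory is due to Patimo \cite{Pat}. Other categories built from non-simple reflections are studied in \cite{GT,Shc}.

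Amini, Huh and Larson \cite{AHL} prove a decomposition theorem for finite-dimensional Lefschetz modules, and Proposition~\ref{prop: decomposition} is an equivariant counterpart of it. We need the equivariant statement because $\overline M$ does not determine $M$ (Example~\ref{ex: SL2}).

Several of our tools adapt known ideas. The specialization at $\gamma$ is used in Williamson's local Hodge theory \cite{Wil16}. The bases of Section~\ref{sec: cellular} are versions of equivariant Thom classes \cite{GZ} and of light leaves \cite{Lib}; Thom classes were applied to hard Lefschetz in low dimension in \cite{CK}. Lemma~\ref{lem: Schwarz} is a real form of the Ahlfors--Schwarz lemma for period domains \cite{GS}. The proof of Proposition~\ref{prop: decomposition} is modelled on Schmid's $SL_2$-orbit theorem \cite{Sch} and ends with a splitting argument of Deligne \cite{Del}. We prove all the versions that we use.

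As in \cite{LR}, the categories considered here correspond to the trivial block for connected $K$. We do not treat other blocks, and we do not give a combinatorial labelling of $\mc B$ in general.

\section{Index of notation}

\noindent $\mf a,W_K,P,P^K,\phi,\mc X,P_x,\mc N$: the datum and its category (\ref{sec: intro categories})

\smallskip\noindent $c_p(b)$: coefficient of $\delta_p$ in an element $b$ of the Hecke algebra $\mathbf H$ (\ref{sec: Coxeter})

\smallskip\noindent $\gamma,C_K,\mc X^+,\beta_r,\ell_K,w_K$: base point and Coxeter structure of $W_K$ (\ref{sec: chambers})

\smallskip\noindent $E(x,\ul s)$, $T$: Bott--Samelson objects and towers (\ref{sec: towers})

\smallskip\noindent $M_\gamma$: specialization of $M$ along the line through $\gamma$ (\ref{sec: polarized bimodules})

\smallskip\noindent $M_\Omega$: elements of $M$ supported on $\Omega$ (\ref{sec: cellular modules})

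\smallskip\noindent $(V,Q,F)$, $Q_L$, $H_k$, $h$: filtered space, twisted form, Hodge decomposition and metric (\ref{sec: Schwarz})

\section{Preliminaries}

\subsection{Coxeter groups and Soergel bimodules}\label{sec: Coxeter}
We assume that $S$ is finite. Let $\mf h$ be a finite-dimensional real vector space with linearly independent roots $\alpha_s\in\mf h^*$ and linearly independent coroots $\alpha_s^\vee\in\mf h$, such that $\alpha_s(\alpha_{s'}^\vee)=-2\cos(\pi/m_{ss'})$. Up to a trivial summand, this is the reflection faithful realization of \cite{Soe,EW}. For a Weyl group, the root datum gives such an $\mf h$ after rescaling.

The chamber $C$ is defined by $\alpha_s>0$ for all $s$. We call $\lambda\in\mf h^*$ \emph{dominant} if $\lambda(\alpha_s^\vee)>0$ for all $s$. We use the following facts \cite[Ch.~5]{Hum}. The Tits cone $W\overline C$ is convex. The stabilizer of one of its points is generated by the reflections in the walls through that point, and acts freely on the chambers cut out by those walls. For a reflection $t$ with positive root $\alpha_t$, the conditions $tp>p$, $\alpha_t|_{pC}>0$ and $(p\lambda)(\alpha_t^\vee)>0$ are equivalent, where $\lambda$ is dominant. Hence
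\begin{equation}\label{eq: monotone}
p<q\quad\Longrightarrow\quad(p\lambda)(a)>(q\lambda)(a)\qquad(\lambda\text{ dominant},\ a\in C).
\end{equation}

Shifts are given by $M(1)^i=M^{i+1}$. In the graded rank $\grk$ of a free module, a generator of degree $d$ contributes $v^d$. Morphisms have degree $0$, and $\Hom^\bullet$ denotes maps of all degrees. Put $B_s=R\otimes_{R^s}R(1)$, and $BS(\ul s)=B_{s_1}\otimes_R\cdots\otimes_RB_{s_l}$ for a word $\ul s=(s_1,\dots,s_l)$. The functor $-\otimes_RB_s$ is self-adjoint, with unit and counit induced by maps of $R$-bimodules.

The Hecke algebra $\mathbf H$ has standard basis $\delta_p$, with $\delta_s^2=1+(v^{-1}-v)\delta_s$. Put $b_s=\delta_s+v$ and $b_{\ul s}=b_{s_1}\cdots b_{s_l}$, and let $c_p(b)$ be the coefficient of $\delta_p$ in $b$. If $R_p$ is $R$ with right action twisted by $p$, then Soergel's formula \cite[Thm.~5.15]{Soe} gives
\begin{equation}\label{eq: Soergel}
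\grk_R\Hom^\bullet(R_p,BS(\ul s))=v^{\ell(p)}c_p(b_{\ul s}).
\end{equation}

\subsection{Chambers in $\mf a$}\label{sec: chambers}
Fix a datum $(\mf a,W_K)$ and a point $\gamma\in C\cap\mf a$. Points of the chambers $xC$ have trivial stabilizer in $W$. Hence $W_K$ acts faithfully on $\mf a$, and for $x\in\mc X$ the convex set $xC\cap\mf a$ lies in a single chamber of $W_K$. Let $C_K$ be the chamber of $W_K$ containing $\gamma$. It determines simple reflections, a length function $\ell_K$, a Bruhat order, a longest element $w_K$, and a positive root $\beta_r\in\mf a^*$ and coroot $\beta_r^\vee$ for each reflection $r\in W_K$. We normalize the roots by an invariant inner product.

The set $\mc X^+=\{x\in\mc X\mid xC\cap\mf a\subseteq C_K\}$ represents $W_K\backslash\mc X$. For $u\in W_K$, the action of $u$ on $P$ is an isomorphism $P_x\simeq P_{ux}$ of $(P^K,R)$-bimodules, so $\mc N$ is generated by the $P_x$ with $x\in\mc X^+$.

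\begin{lemma}\label{lem: chambers}
Let $r\in W_K$ be a reflection of $\mf a$.
\begin{enumerate}
\item If $x\in\mc X^+$ and $\lambda$ is dominant, then $\phi(x\lambda)(\beta_r^\vee)>0$. That is, $\phi(x\lambda)$ is dominant for $W_K$.
\item Let $x,y\in\mc X$, and suppose that $\beta_r$ has the same sign on $xC\cap\mf a$ and $yC\cap\mf a$. Then there is a chain $x^{-1}y=p_0<p_1<\dots<p_j=x^{-1}ry$ in $W$ with $p_i=t_ip_{i-1}$, where each $t_i$ is a reflection and $\phi(x\alpha_{t_i})$ is a non-zero multiple of $\beta_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $a\in xC\cap\mf a$. By \eqref{eq: monotone}, $\lambda(x^{-1}a)>\lambda(x^{-1}ra)$. The difference is $\beta_r(a)\,\phi(x\lambda)(\beta_r^\vee)$, and $\beta_r(a)>0$.

(2) The points $(a+ra)/2$ with $a\in yC\cap\mf a$ lie in the Tits cone and fill an open subset of the hyperplane $\mf a^r$. Choose one of them, $c$, such that every wall of $W$ through $c$ contains $\mf a^r$. Its stabilizer $W_c$ contains $r$, and the roots of $W_c$ restrict to non-zero multiples of $\beta_r$. So no wall of $W_c$ separates $xC$ from $yC$. For any other $q\in W_cy$, the wall of some reflection $t\in W_c$ separates $xC$ from $qC$, which means that $x^{-1}tq<x^{-1}q$. Starting at $q=ry$ and descending, we must end at $y$.
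\end{proof}

\subsection{Bott--Samelson objects and towers}\label{sec: towers}
For $x\in\mc X^+$ set
\[
E(x,\ul s)=P_x(\ell_K(w_K))\otimes_RBS(\ul s).
\]
The objects of $\mc N$ are the summands of sums of shifts of these. Spaces of degree $0$ morphisms are finite-dimensional, so $\mc N$ is Krull--Schmidt.

Given also a word $(r_1,\dots,r_m)$ in the simple reflections of $W_K$, define the \emph{tower}
\[
T=P\otimes_{P^{r_1}}P\otimes\cdots\otimes_{P^{r_m}}P_x\otimes_{R^{s_1}}R\otimes\cdots\otimes_{R^{s_l}}R,\qquad n=m+l.
\]
It is a commutative graded ring and a $(P,R)$-bimodule, free on the left. We number its tensor factors $0,\dots,n$ and call them \emph{slots}.

If $n>0$, then $T=T^-\otimes_{A^s}A$, where $T^-$ is the tower with the last letter removed and $(A,s)$ is $(R,s_l)$ or $(P,r_m)$. Let $\partial_s$ be the Demazure operator. Define $\int\colon T\to P$ inductively by $\int(f\otimes g)=\int(f\,\partial_sg)$, starting from the identity for $n=0$. Since $A$ is a Frobenius extension of $A^s$, the form $\langle f,f'\rangle=\int ff'$ is perfect of degree $-2n$.

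The ring $P$ is also a Frobenius extension of $P^K$, with trace $\partial_{w_K}$ \cite[Ch.~24]{EMTW}. Composing the form for $m=0$ with $\partial_{w_K}$ shows that $E(x,\ul s)$ is self-dual. In particular, $\DD$ preserves $\mc N$.

\begin{lemma}\label{lem: summand}
If $(r_1,\dots,r_m)$ is a reduced word for $w_K$, then $P\otimes_{P^K}E(x,\ul s)$ is a summand of a shift of $T$.
\end{lemma}

\begin{proof}
Map $P\otimes_{P^K}P$ to $P\otimes_{P^{r_1}}\cdots\otimes_{P^{r_m}}P$ by $f\otimes g\mapsto f\otimes1\otimes\cdots\otimes1\otimes g$. The form on the target pulls back to $ff'\partial_{w_K}(gg')$, which is perfect. So the map is injective, and the orthogonal complement of its image is a complementary sub-bimodule. Now tensor with $P_x\otimes_RBS(\ul s)$.
\end{proof}

\subsection{Polarized bimodules}\label{sec: polarized bimodules}
Let $z$ have degree $2$, and map $P\to\R[z]$ by $f\mapsto f(z\gamma)$. For $M\in\mc N$ and a tower $T$, put
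\[
M_\gamma=\R[z]\otimes_{P^K}M,\qquad T_\gamma=\R[z]\otimes_PT.
\]

Let $M$ be a graded $(\R[z],R)$-bimodule which is free of finite rank on the left, and put $\overline M=M/zM$. Suppose that $M$ has a perfect symmetric $\R[z]$-bilinear form of degree $0$ for which the right action is self-adjoint. We call $M$ \emph{polarized} if $\overline M$ is concentrated in degrees of one parity and the following hold for all dominant $\rho$ and all $i\geq0$.
\begin{itemize}
\item (Hard Lefschetz) The map $\rho^i\colon\overline M{}^{-i}\to\overline M{}^i$ is bijective.
\item (Hodge--Riemann) The form $(-1)^{(i_0-i)/2}\langle a,b\rho^i\rangle$ is positive definite on the \emph{primitive subspace} $\overline M{}^{-i}\cap\ker\rho^{i+1}$. Here $-i_0$ is the lowest degree of $\overline M$.
\end{itemize}

\begin{lemma}\label{lem: polarized}
Let $M$ and $M'$ be polarized.
\begin{enumerate}
\item $\Hom^d(M,M')=0$ for $d<0$.
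\item If $f\in\Hom^0(M,M')$ is non-zero and $f^*$ is its adjoint, then $f^*f$ is not nilpotent.
\item Every non-zero summand of $M$ is polarized by the restriction of the form, up to sign.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f$ have degree $d<0$ and let $a\in\overline M{}^{-i}$ be primitive. Then $\overline f(a)$ has degree $-(i-d)$ and is killed by $\rho^{i+1}$. Since $i+1\leq i-d$, it is zero. So $\overline f=0$, and $f=zf'$ with $f'$ of degree $d-2$. Repeating the argument gives $f=0$.

(2) By (1), $\overline f\neq0$, so $\overline f$ is non-zero on some primitive subspace. The maps $\overline f$ and $\overline{f^*}$ preserve primitive subspaces and are adjoint for the definite forms on them. Hence $f^*f$ induces a non-zero self-adjoint operator on a definite space.

(3) A summand $M_1$ satisfies hard Lefschetz, and its primitive subspaces lie in those of $M$, so they are definite. Thus the form is non-degenerate on $\overline M_1$, and is perfect on $M_1$ by Nakayama's lemma.
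\end{proof}

\begin{example}[The category for $SL_2(\R)$]\label{ex: SL2}
Here $W=\{1,s\}$, $\mf a=\mf h$ and $W_K=1$, and $\mc B=\{R_1,R_s,B_s\}$. There are no non-zero maps between $R_1$ and $R_s$, or between their specializations. Yet $\overline R_1\simeq\overline R_s$ as $R$-modules. This is the reason for keeping the variable $z$.
\end{example}

\section{Cellular bases}\label{sec: cellular}

In this section we show that a tower has a basis which is triangular for the Bruhat order in all slots at once. The induction requires a stronger statement, involving every translate of the order.

\subsection{Cellular modules}\label{sec: cellular modules}
Let $(\Gamma,A)$ be $(W,R)$ or $(W_K,P)$. In this subsection we write $\alpha_r$ for the positive roots of $\Gamma$ in both cases. Let $A'$ be obtained from $A$ by inverting the roots of $W$, or their restrictions to $\mf a$. By Lemma~\ref{lem: chambers}(2), the roots of $\Gamma$ are invertible in $A'$.

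Let $\Sigma$ be a poset with an action of $\Gamma$, which need not preserve the order. A \emph{labelled module} is a graded free $A$-module $M$ of finite rank with a decomposition $A'\otimes_AM=\bigoplus_{\sigma\in\Sigma}M^\sigma$ into graded submodules. For $\Omega\subseteq\Sigma$, put $M_\Omega=M\cap\bigoplus_{\sigma\in\Omega}M^\sigma$. We call $\Omega$ an \emph{upper set} if it is closed under going up.

\begin{definition}
A labelled module is \emph{cellular} if the following hold for every $u\in\Gamma$.
\begin{enumerate}[label=(C\arabic*)]
\item There are a homogeneous basis $(b_i)$ of $M$ and labels $\sigma_i\in\Sigma$ such that $b_i\in M_{u\{\sigma\geq\sigma_i\}}$, and the components of the $b_i$ in $M^{u\sigma_i}$ form a basis of $A'\otimes_AM$.
\item If $\Omega$ is an upper set and $r$ is a reflection with $ru>u$, then $M_{u\Omega}\subseteq M_{ru\Omega}+\alpha_rM$.
\end{enumerate}
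\end{definition}

If (C1) holds and $\Omega$ is an upper set, then $M_{u\Omega}$ is spanned by the $b_i$ with $\sigma_i\in\Omega$. To see this, consider a minimal label outside $\Omega$ occurring in a linear combination. In particular, $M_{u\Omega}$ is a direct summand of $M$.

Let $s\in\Gamma$ be a simple reflection. The map $f\otimes m\mapsto(fm,s(f)m)$ identifies $M'=A\otimes_{A^s}M$ with
\[
\{(m_1,m_2)\in M\oplus M\mid m_1\equiv m_2\bmod\alpha_sM\},
\]
on which $f\in A$ acts by $(f,s(f))$. We label $M'$ by $\Gamma\times\Sigma$, with the product order and the diagonal action. The summand $M^\sigma$ of the first copy gets the label $(1,\sigma)$, and that of the second copy gets $(s,s\sigma)$. The flip $(m_1,m_2)\mapsto(m_2,m_1)$ is $s$-semilinear and multiplies labels by $s$.

\begin{lemma}\label{lem: induction}
If $M$ is cellular, then so is $M'$.
\end{lemma}

\begin{proof}
(C1). Using the flip, we may assume that $su>u$. Take bases of $M$ as in (C1): $(b_i)$ with labels $\sigma_i$ for $u$, and $(c_j)$ with labels $\sigma'_j$ for $su$. By (C2) there is a homogeneous $b_i'\in M_{su\{\sigma\geq\sigma_i\}}$ with $b_i'\equiv b_i\bmod\alpha_sM$. The elements $(b_i,b_i')$ and $(0,\alpha_sc_j)$ form a basis of $M'$. Since $u^{-1}<u^{-1}s$, they satisfy (C1) with labels $(u^{-1},\sigma_i)$ and $(u^{-1}s,\sigma_j')$.

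(C2). Let $\Omega\subseteq\Gamma\times\Sigma$ be an upper set. For $w\in\Gamma$ put $\Omega_w=\{\sigma\mid(w^{-1},\sigma)\in\Omega\}$ and $M[w]=M_{w\Omega_w}$. Then
\[
M'_{w\Omega}=M'\cap(M[w]\oplus M[sw]).
\]
The $\Omega_w$ are upper sets which increase with $w$, so (C2) for $M$ gives
\begin{equation}\label{eq: slices}
M[w]\subseteq M[rw]+\alpha_rM\qquad\text{whenever }rw>w.
\end{equation}

Let $ru>u$ and $(m_1,m_2)\in M'_{u\Omega}$. If $r=s$, then the flip of this element lies in $M'_{su\Omega}$ and differs from it by an element of $\alpha_sM'$.

Suppose that $r\neq s$. Then $s\alpha_r$ is the positive root of $srs$, and $sru>su$. By \eqref{eq: slices} we can write
\[
m_1=m_1'+\alpha_rn_1,\qquad m_2=m_2'+(s\alpha_r)n_2,\qquad m_1'\in M[ru],\quad m_2'\in M[sru].
\]
Again by \eqref{eq: slices}, one of $M[ru]$ and $M[sru]$ is contained in the other modulo $\alpha_sM$. The two cases are symmetric; say that the larger is $M[sru]$. Since $s\alpha_r\equiv\alpha_r$ modulo $\alpha_s$, the image of $m_1'-m_2'$ in $M/\alpha_sM$ is divisible by $\alpha_r$. It also lies in the image of $M[sru]$, which is a direct summand. So after adding an element of $(s\alpha_r)M[sru]$ to $m_2'$ and adjusting $n_2$, we have $m_1'\equiv m_2'$. Then $\alpha_r(n_1-n_2)\in\alpha_sM$, and hence $n_1\equiv n_2$. This shows that
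\[
(m_1,m_2)=(m_1',m_2')+\alpha_r\cdot(n_1,n_2)\in M'_{ru\Omega}+\alpha_rM'.\qedhere
\]
\end{proof}

\subsection{Towers are cellular}

\begin{lemma}\label{lem: restriction}
Let $M$ be cellular for $(W,R)$, and let $x\in\mc X^+$. Label $\widetilde M=P_x\otimes_RM$ by giving the summand coming from $M^\sigma$ the label $x\sigma$. Then $\widetilde M$ is cellular for $(W_K,P)$.
\end{lemma}

\begin{proof}
Let $u\in W_K$. A basis of $M$ satisfying (C1) for $x^{-1}u$ gives a basis of $\widetilde M$ satisfying (C1) for $u$. Hence $\widetilde M_{u\Omega}=P_x\otimes_RM_{x^{-1}u\Omega}$ for upper sets $\Omega$. If $ru>u$ in $W_K$, then $\beta_r$ is positive on both $xC\cap\mf a$ and $uC\cap\mf a$. Apply (C2) for $M$ along the chain from $x^{-1}u$ to $x^{-1}ru$ provided by Lemma~\ref{lem: chambers}(2). Each root in the chain acts on $\widetilde M$ by a multiple of $\beta_r$.
\end{proof}

\begin{corollary}\label{cor: cellular}
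\leavevmode
\begin{enumerate}
\item A tower $T$ is cellular for $(W_K,P)$, with labels in $W_K^m\times W^l$ under the product order. Each $T^\sigma$ has rank at most one. If $\sigma=(w_1,\dots,w_n)$, then a polynomial $f$ in slot $i$ acts on $T^\sigma$ by the restriction of $w_if$ to $\mf a$.
\item Let $B=BS(\ul s)$, labelled by $W$ so that $g\in R$ acts on the right of $B^p$ by $pg$. Then $B_{W\smallsetminus p}$ is a summand of the left $R$-module $B$. If $t$ is a reflection with $tp>p$, then $B_{W\smallsetminus p}\subseteq B_{W\smallsetminus tp}+\alpha_tB$.
\end{enumerate}
\end{corollary}

\begin{proof}
The module $R$, with a single label, is cellular. Applying Lemma~\ref{lem: induction} for $s_l,\dots,s_1$ shows that $B$ is cellular with labels in $W^l$. Statement (2) is the case $u=p$, with $\Omega$ the set of labels whose last coordinate is not $1$; for $l=0$ it is clear. For (1), continue with Lemma~\ref{lem: restriction} and then with Lemma~\ref{lem: induction} for $r_m,\dots,r_1$. The action of the slots is read off from the construction.
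\end{proof}

\section{Morphisms}

\subsection{The hom formula}
Put $\pi_K=\sum_{u\in W_K}v^{2\ell_K(u)}$. This is the graded rank of $P$ over $P^K$.

\begin{theorem}\label{thm: hom}
For $M,M'\in\mc N$, the graded $P^K$-module $\Hom^\bullet(M,M')$ is free of finite rank, and the natural map
\[
\R[z]\otimes_{P^K}\Hom^\bullet(M,M')\to\Hom^\bullet(M_\gamma,M'_\gamma)
\]
is bijective. If $x,y\in\mc X^+$ and $\ul s^{\,\mathrm{rev}}$ denotes the reverse of $\ul s$, then
\begin{equation}\label{eq: hom}
\grk\Hom^\bullet(E(x,\ul s),E(y,\ul s'))=\pi_K\sum_{u\in W_K}v^{\ell(y^{-1}ux)-2\ell_K(u)}\,c_{y^{-1}ux}(b_{\ul s'}b_{\ul s^{\,\mathrm{rev}}}).
\end{equation}
\end{theorem}

\begin{proof}
The first two assertions pass to sums, summands and shifts. By adjunction we may therefore take $M=P_x$ and $M'=P_y\otimes_RB$, with $B$ a Bott--Samelson bimodule. Label $M'$ by $W$, so that $g\in R$ acts on the summand with label $w$ by $\phi(wg)$. This summand comes from $B^{y^{-1}w}$. Put $\Omega=W_Kx$.

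\emph{Step 1: $M'_\Omega$ is a summand of the left $P$-module $M'$.} For $w\in W$, let $M'(w)=M'/M'_{W\smallsetminus w}$. It is free by Corollary~\ref{cor: cellular}(2). Suppose that $ru<u$ in $W_K$. Then $\beta_r$ is positive on $yC\cap\mf a$ and on $ruxC\cap\mf a$. So Lemma~\ref{lem: chambers}(2) and Corollary~\ref{cor: cellular}(2) give
\[
M'_{W\smallsetminus rux}\subseteq M'_{W\smallsetminus ux}+\beta_rM'.
\]
Hence, if an element of $M'$ vanishes at $u'x$ for all $u'<u$, its image in $M'(ux)$ is divisible by $e_u=\prod_{ru<u}\beta_r$.

Conversely, let $\xi_u\in P\otimes_{P^K}P$ be the equivariant Schubert class of $u$. Its image under $f\otimes g\mapsto f\,u'(g)$ is zero unless $u'\geq u$, and is $e_u$ for $u'=u$. (These classes exist for any finite reflection group: apply Demazure operators to the class supported at $w_K$, as in \cite{KK}.) Lift $\xi_u$ to $P\otimes R$ using the surjection $g\mapsto\phi(xg)$. Acting by the lift produces elements of $M'$ which vanish at $u'x$ unless $u'\geq u$, and which have any prescribed value in $e_uM'(ux)$.

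Enumerating $W_K$ by length, we conclude that $M'/M'_{W\smallsetminus\Omega}$ has a filtration with subquotients $e_uM'(ux)$. In particular it is free. The summands with different labels are orthogonal for the perfect $P$-valued form on $M'$. So $M'_\Omega$ is the orthogonal complement of $M'_{W\smallsetminus\Omega}$. It is therefore a summand, and is dual to $M'/M'_{W\smallsetminus\Omega}$.

In the same way $B/B_{W\smallsetminus p}$ is dual to $B_{\{p\}}=\Hom^\bullet(R_p,B)$. With \eqref{eq: Soergel}, this shows that the graded rank of $M'_\Omega$ over $P^K$ is the right side of \eqref{eq: hom}.

\emph{Step 2: $\Hom^\bullet(P_x,M')=M'_\Omega$.} We have $P_x=(P^K\otimes R)/I$, where $I$ is the ideal of the closed subvariety $\mc Z=\{([a],x^{-1}a)\}$ of $\mf a/W_K\times\mf h$. So $\Hom^\bullet(P_x,M')$ consists of the elements killed by $I$. On the summand with label $w$, the ring $P^K\otimes R$ acts through restriction along $a\mapsto([a],w^{-1}a)$. This map lands in $\mc Z$ if $w\in\Omega$. If $w\notin\Omega$, it does not even send $\gamma$ into $\mc Z$, because $\gamma$ has trivial stabilizer. The claim follows, since the summands are torsion-free.

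\emph{Step 3: specialization.} Likewise $\Hom^\bullet((P_x)_\gamma,M'_\gamma)$ consists of the elements of $M'_\gamma$ killed by $I$. The orbit $W_K\gamma$ is free and avoids all walls of $W$. So $M'_\gamma/(z-1)$ is the direct sum, over $u\in W_K$ and $w\in W$, of the fibre at $u\gamma$ of the summand with label $w$. This fibre is supported at the point $([\gamma],w^{-1}u\gamma)$, which lies in $\mc Z$ exactly when $w\in\Omega$. Thus the part of $M'_\gamma/(z-1)$ killed by $I$ is the image of $\R[z]\otimes_{P^K}M'_\Omega$. By Step 1 the latter is a summand of $M'_\gamma$. A homogeneous element of a graded free $\R[z]$-module vanishes if it vanishes at $z=1$, so this summand is the whole submodule killed by $I$.
\end{proof}

\begin{corollary}\label{cor: specialization}
An object $M\in\mc N$ is indecomposable if and only if $M_\gamma$ is. Moreover, $M\simeq M'$ if and only if $M_\gamma\simeq M'_\gamma$.
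\end{corollary}

\begin{proof}
By Theorem~\ref{thm: hom}, $\Hom^\bullet(M,M')/P^K_+=\Hom^\bullet(M_\gamma,M'_\gamma)/z$. The degree $0$ endomorphisms which vanish in these quotients form nilpotent ideals, since the endomorphism rings are bounded below. So idempotents and isomorphisms lift on both sides.
\end{proof}

\section{Polarized filtrations}

This section contains the analytic part of the argument, and is independent of Coxeter groups. We prove that ampleness survives deformation, that it passes to projective line bundles, and that its degenerations are direct sums of polarized pieces.

\subsection{A Schwarz lemma}\label{sec: Schwarz}
Let $V$ be a finite-dimensional real vector space with an increasing filtration $(F_k)_{k\in\Z}$, going from $0$ to $V$. A symmetric form $q$ \emph{polarizes} $F$ if, for every $k$, the form $(-1)^kq$ is positive definite on
\[
H_k=\{a\in F_k\mid q(a,F_{k-1})=0\}.
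\]
By induction on $k$, this is equivalent to $q$ being non-degenerate on each $F_k$, with a signature prescribed by the dimensions. So the condition is open and closed among forms which are non-degenerate on every $F_k$.

If $q$ polarizes $F$, then $V=\bigoplus H_k$, and $h=\bigoplus(-1)^kq|_{H_k}$ is an inner product, the \emph{Hodge metric}. We write $X^\dagger$ for the $h$-adjoint, and use the inner product $\langle X,X'\rangle=\tr(X^\dagger X')$ and its norm on operators. The $q$-adjoint of an operator of degree $d$ for the grading $\bigoplus H_k$ is $(-1)^dX^\dagger$. Hence a $q$-self-adjoint operator with $XF_k\subseteq F_{k+1}$ has the form
\begin{equation}\label{eq: components}
X=J+X_0-J^\dagger,\qquad JH_k\subseteq H_{k+1},\quad X_0H_k\subseteq H_k,\quad X_0^\dagger=X_0.
\end{equation}

\begin{definition}
A \emph{self-dual filtered space of weight $n$} is a triple $(V,Q,F)$, where $Q$ is a non-degenerate symmetric form with $F_k^\perp=F_{n-1-k}$ for all $k$. An operator $L$ is \emph{admissible} if it is self-adjoint and $LF_k\subseteq F_{k+1}$. It \emph{polarizes} $V$ if $Q_L=Q(\cdot,e^L\cdot)$ polarizes $F$. It is \emph{ample} if $tL$ polarizes $V$ for all $t>0$.
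\end{definition}

For such a space put $\kappa=2\sum_k(k-n/2)^2\dim\gr_k^FV$. For a form $q$ put $\tau(q)=\prod_{F_k\neq V}\det(q|_{F_k})$, computed in a fixed basis adapted to $F$.

\begin{lemma}\label{lem: Schwarz}
Let $L$ and $X$ be commuting admissible operators, and suppose that $L+tX$ polarizes $V$ for $t_-<t<t_+$. Decompose $X$ as in \eqref{eq: components} for $q_t=Q_{L+tX}$, and put $\omega(t)=|J|^2$.
\begin{enumerate}
\item $(\log|\tau(q_t)|)''=-\omega(t)$.
\item $\omega(t)\leq\kappa c^2/\sin^2(c(t-t_-))$, where $c=\pi/(t_+-t_-)$. If $t_+=\infty$, then $\omega(t)\leq\kappa/(t-t_-)^2$.
\item $|X|^2=\tr X^2+4\omega(t)$, and $|\frac d{dt}h_t(a,a)|\leq|X|\,h_t(a,a)$ for $a\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\iota_t\colon\gr^FV\to V$ be the splitting given by the $H_k$, and use it to transport everything to $\gr^FV$. Then $J=\gr X$ is constant. For $a\in\gr_k^FV$, the derivative $\iota'a$ lies in $F_{k-1}$. Differentiating $q_t(\iota a,F_{k-1})=0$ gives $\iota'=\iota J^\dagger$. Differentiating $(-1)^kq_t(\iota a,\iota a)$ then gives $h'=h(X_0\cdot,\cdot)$ on $\gr^FV$. Finally $(\iota^{-1}X\iota)'=[\iota^{-1}X\iota,J^\dagger]$, whose components are
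\[
X_0'=[J,J^\dagger],\qquad(J^\dagger)'=[J^\dagger,X_0].
\]

(1) The derivative of $\log|\det(q_t|_{F_k})|$ is $\sum_{j\leq k}\tr(X_0|_{\gr_j})$. Its second derivative is the telescoping sum $\sum_{j\leq k}\tr([J,J^\dagger]|_{\gr_j})=-|J|_{\gr_k}|^2$. Now sum over $k$.

(2) We may assume that $J\neq0$, so that $\omega>0$ everywhere. From $\omega=\tr JJ^\dagger$ we get
\[
\omega'=\langle[X_0,J],J\rangle,\qquad\omega''=|[J,J^\dagger]|^2+|[X_0,J]|^2.
\]
By Cauchy--Schwarz, $(\log\omega)''\geq|[J,J^\dagger]|^2/\omega$. Let $Y$ act on $\gr_k^FV$ by $k-n/2$. Then $|Y|^2=\kappa/2$ and $\langle Y,[J,J^\dagger]\rangle=\langle[Y,J],J\rangle=\omega$. A second use of Cauchy--Schwarz gives
\[
(\log\omega)''\geq2\omega/\kappa.
\]
The function $\omega_*=\kappa c^2/\sin^2(c(t-t_-))$ satisfies this with equality. After shrinking the interval slightly, $\log(\omega/\omega_*)$ tends to $-\infty$ at both ends. At its maximum we have $0\geq2(\omega-\omega_*)/\kappa$, so $\omega\leq\omega_*$ throughout. Passing to the limit gives both bounds.

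(3) We have $\tr X^2=|X_0|^2-2\omega$ and $|X|^2=|X_0|^2+2\omega$. For a fixed vector $a\in V$, the formulas for $\iota'$ and $h'$ give $\frac d{dt}h_t(a,a)=h_t((X_0-J-J^\dagger)a,a)$. The operator here has norm $|X|$.
\end{proof}

\begin{proposition}\label{prop: deformation}
Let $\mc K$ be a connected set of admissible operators. Suppose that for every $L\in\mc K$ there is $t_0>0$ such that $\tau(Q_{tL'})\neq0$ for all $t\geq t_0$ and all $L'\in\mc K$ near $L$. If one element of $\mc K$ is ample, then all are.
\end{proposition}

\begin{proof}
For $a\in F_i$ and $b\in F_j$, self-duality gives $Q_{tL}(a,b)=O(t^{n-i-j})$ as $t\to0$. Put $d_i=\dim\gr_i^FV$, so that $d_i=d_{n-i}$. Then $\tau(Q_{tL})$ vanishes at $t=0$ to order at least
\[
\sum_k\sum_{i\leq k}d_i(n-2i)=\sum_id_i(n-2i)(n/2-i)=\kappa.
\]
So $f(t,L)=t^{-\kappa}|\tau(Q_{tL})|$ is continuous on $[0,\infty)\times\mc K$. If $L$ is ample, then Lemma~\ref{lem: Schwarz} gives $(\log f)''=\kappa/t^2-\omega\geq0$. Hence
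\begin{equation}\label{eq: convex}
f(t_1,L)\leq f(t,L)^{c}f(t_2,L)^{1-c}\qquad\Bigl(0\leq t<t_1<t_2,\quad c=\frac{t_2-t_1}{t_2-t}\Bigr).
\end{equation}

Let $L\in\mc K$ be a limit of ample elements of $\mc K$. Then \eqref{eq: convex} holds for $L$. By hypothesis $f(t_1,L)>0$ for large $t_1$, so $f(t,L)>0$ for all $t\geq0$. Since signatures are locally constant, $L$ is ample. Thus the ample elements form a closed set.

Now let $L$ be ample. We have just seen that $f(\cdot,L)>0$ on $[0,t_0]$. For $L'$ near $L$, compactness gives $f(\cdot,L')>0$ on $[0,t_0]$, and the hypothesis gives the same on $[t_0,\infty)$. Since $t_0L'$ polarizes $V$, it follows that $L'$ is ample. Thus the ample elements also form an open set.
\end{proof}

\begin{example}[The object $B_s$ for $SL_2(\R)$]
Specializing $B_s$ gives $V=\R^2$, with $F_0$ the diagonal and $Q(a,a)=a_1^2-a_2^2$. For $L=\mathrm{diag}(1/2,-1/2)$ we find $\kappa=1$, $\tau(Q_{tL})=2\sinh(t/2)$ and $\omega=1/(4\sinh^2(t/2))$. Inequality \eqref{eq: convex} is the log-convexity of $\sinh(t/2)/t$.
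\end{example}

\subsection{Projective line bundles}
The next result supplies the first ample operator.

\begin{proposition}\label{prop: line bundle}
Let $L$ and $\alpha$ be commuting admissible operators, with $\alpha$ invertible, and let $c>0$. Suppose that $L+t\alpha$ polarizes $V$ for $0\leq t\leq c$. Filter $V\oplus V$ by
\[
F'_k=\{(f_+,f_-)\in F_k\oplus F_k\mid f_+-f_-\in\alpha F_{k-1}\}.
\]
Then the quadratic form $q'(f_+,f_-)=Q_{L+c\alpha}(f_+,\alpha^{-1}f_+)-Q_L(f_-,\alpha^{-1}f_-)$ polarizes $F'$.
\end{proposition}

\begin{proof}
Fix $k$, and write $q_t=Q_{L+t\alpha}$. Let $\Pi_t$ be the projection onto the sum of the $H_j$ with $j\not\equiv k\bmod2$, for the form $q_t$. It maps $F_k$ into $F_{k-1}$. Given $f_-\in F_k$, solve
\[
f'(t)=-\alpha\Pi_tf(t),\qquad f(0)=f_-,
\]
in $F_k$, and put $f_+=f(c)$. Then $(f_+,f_-)\in F'_k$, and
\begin{align*}
\frac d{dt}q_t(f,\alpha^{-1}f)&=q_t(f,f)-2q_t(f,\Pi_tf)\\
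&=q_t(f-\Pi_tf,f-\Pi_tf)-q_t(\Pi_tf,\Pi_tf)=(-1)^kh_t(f,f).
\end{align*}
Integrating, we obtain a subspace of $F'_k$ of dimension $\dim F_k$ on which $(-1)^kq'$ is positive definite. The same construction for $k-1$ gives a subspace of dimension $\dim F_{k-1}$ on which it is negative definite. Since $\dim F'_k=\dim F_k+\dim F_{k-1}$, this determines the signature of $q'$ on every $F'_k$. In particular, $q'$ is non-degenerate on $F'_k$, and $(-1)^kq'$ has the same negative index on $F'_k$ as on $F'_{k-1}$. So it is positive definite on the orthogonal complement of $F'_{k-1}$ in $F'_k$.
\end{proof}

\subsection{A decomposition theorem}

\begin{proposition}\label{prop: decomposition}
Let $(V,Q,F)$ be self-dual of weight $n$. Let $\mf l$ be a vector space of commuting admissible operators, $\mc K_0\subseteq\mf l$ a non-empty open convex cone, and $\eta$ an admissible operator commuting with $\mf l$. Suppose that $\lambda+t\eta$ polarizes $V$ for all $\lambda\in\mc K_0$ and $t>0$.

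Then $V$ has an increasing filtration $U$ by $\mf l$-submodules, with $\eta U_j\subseteq U_{j+2}$ and $Q(U_i,U_j)=0$ for $i+j<0$, which has the following properties. Give $\gr V=\gr^UV$ the induced form $Q$ and filtration $F$. Let $N$ be the operator of degree $2$ induced by $\eta$, and put $V_j=\gr_{-j}V\cap\ker N^{j+1}$ for $j\geq0$.
\begin{enumerate}
\item The maps $N^j\colon\gr_{-j}V\to\gr_jV$ are bijective, and
\[
F_k\gr V=\bigoplus_{0\leq i\leq j}N^iF_{k-i}V_j.
\]
\item With the form $Q_j=Q(\cdot,N^j\cdot)$, the space $V_j$ is self-dual of weight $n-j$, and every $\lambda\in\mc K_0$ is ample on it.
\item $V\simeq\gr V$ as $F$-filtered $\mf l$-modules.
\end{enumerate}
\end{proposition}

\begin{proof}
We define $U$ by the growth of the Hodge metric, show that the limit carries an action of $\mf{sl}_2$, and then take primitive parts.

\emph{Step 1: the filtration.} Fix $\lambda\in\mc K_0$, and let $h_\epsilon$ be the Hodge metric of $\lambda+\epsilon^2\eta$, for $0<\epsilon\leq1$. By Lemma~\ref{lem: Schwarz}(2) and (3), the norm of any $X\in\mf l$ is bounded uniformly in $\epsilon$ and locally uniformly in $\lambda$. The norm of $\epsilon^2\eta$ is also bounded, and
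\begin{equation}\label{eq: regular}
|\epsilon\,h_\epsilon'(a,b)|\leq\mathrm{const}\cdot|a|\,|b|.
\end{equation}
By Lemma~\ref{lem: Schwarz}(3) again, the metrics for two values of $\lambda$ are comparable, uniformly in $\epsilon$. So
\[
U_j=\{a\in V\mid|a|=O(\epsilon^{-j})\}
\]
does not depend on $\lambda$.

The metric $h_\epsilon$ and the projections onto the $H_k$ are rational expressions in $e^{\lambda+\epsilon^2\eta}$, so they are meromorphic in $\epsilon^2$. Let $\mc O$ be the ring of real analytic germs at $\epsilon=0$, and let $\Lambda$ be the set of elements of $\mc O[\epsilon^{-1}]\otimes V$ of bounded norm. Apply Gram--Schmidt, without normalizing, to a constant basis. This gives an orthogonal meromorphic basis $(e_i)$, where $e_i'$ lies in the span of the $e_j$ with $j<i$. The norm $|e_i|$ is asymptotic to a positive multiple of $\epsilon^{m_i}$ for some $m_i\in\Z$, and $\Lambda$ is the free $\mc O$-module on the $\epsilon^{-m_i}e_i$.

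Differentiating $h_\epsilon(e_i,e_j)=0$ for $j<i$ gives $h_\epsilon(e_i',e_j)=-h_\epsilon'(e_i,e_j)$. By \eqref{eq: regular}, $|\epsilon e_i'|\leq\mathrm{const}\cdot|e_i|$. So $\Lambda$ is stable under $\epsilon\,d/d\epsilon$. It lies between $\epsilon^d\mc O\otimes V$ and $\epsilon^{-d}\mc O\otimes V$ for large $d$, and on the quotient $\epsilon\,d/d\epsilon$ is diagonalizable with eigenspaces $\epsilon^jV$. Hence $\Lambda=\sum_j\mc O\epsilon^jU_j$.

Choose a splitting of $U$, thereby identifying $V$ with $\gr V$, and let $g$ act by $\epsilon^j$ on $\gr_jV$. Then $g(\mc O\otimes V)=\Lambda$, so $h_\epsilon(g\cdot,g\cdot)$ has a positive definite limit.

The lattice $\Lambda$ is preserved by $\mf l$, by $\epsilon^2\eta$, and by the projections onto the $H_k$, since all of these have bounded norm. So $\mf lU_j\subseteq U_j$ and $\eta U_j\subseteq U_{j+2}$. It also follows that $Q_{\lambda+\epsilon^2\eta}$ is a perfect form on $\Lambda$, and that $e^{\lambda+\epsilon^2\eta}$ is an automorphism of $\Lambda$. So $Q$ is perfect on $\Lambda$. This means that $Q(U_i,U_j)=0$ for $i+j<0$ and that the induced form on $\gr V$ is non-degenerate.

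Now transport everything by $g^{-1}$ and let $\epsilon\to0$. The form $Q$, the filtration $F$ and the operator $\lambda$ converge to those induced on $\gr V$, while $\epsilon^2\eta$ converges to $N$. The projections onto the $H_k$ converge as well. We conclude that $\gr V$ is self-dual of weight $n$, and that $\lambda+N$ polarizes it for every $\lambda\in\mc K_0$.

\emph{Step 2: the $\mf{sl}_2$-action.} We now work on $\gr V$, with the Hodge decomposition and metric of $q=Q_{\lambda+N}$. Let $D$ act on $\gr_jV$ by $j$. It preserves $F$, is skew for $Q$, commutes with $\lambda$, and satisfies $[D,N]=2N$. Since $De^N=e^N(D+2N)$, the operator $Z=D+N$ is skew for $q$. It has the same component of Hodge degree $1$ as $N$. Thus
\[
N=J+N_0-J^\dagger,\qquad Z=J+Z_0+J^\dagger,\qquad N_0^\dagger=N_0,\quad Z_0^\dagger=-Z_0.
\]
Put $a=[Z_0,J]$ and $b=[Z_0,N_0]$. The components of $[Z,N]=2N$ in degrees $1$ and $0$ are
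\begin{equation}\label{eq: sl2}
a-[N_0,J]=2J,\qquad b-2[J,J^\dagger]=2N_0.
\end{equation}
The operator $\mathrm{ad}\,Z_0$ is skew and $\mathrm{ad}\,N_0$ is symmetric. Pairing the first equation with $a$ gives $\langle[N_0,J],a\rangle=|a|^2$. Pairing the second with $b$ gives
\[
|b|^2=2\langle[b,J],J\rangle=2\langle[Z_0,[N_0,J]]-[N_0,a],J\rangle=-4\langle[N_0,J],a\rangle=-4|a|^2.
\]
So $a=b=0$, and the skew operator $Z_0$ commutes with the symmetric operator $J+J^\dagger$. But $Z=e^{-N/2}De^{N/2}$ has real eigenvalues, so $Z_0=0$. Now $D=2J^\dagger-N_0$, and \eqref{eq: sl2} gives
\[
[N,J^\dagger]=D,\qquad[D,J^\dagger]=-2J^\dagger.
\]
So $(N,D,J^\dagger)$ defines an action of $\mf{sl}_2$, in which the three operators shift $F$ by $1$, $0$ and $-1$ respectively. The projections onto the summands $N^iV_j$ are polynomials in $D$ and $J^\dagger N$, so they preserve $F$. The inverse of $N^i\colon V_j\to N^iV_j$ is a multiple of $(J^\dagger)^i$. This proves (1).

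\emph{Step 3: primitive parts.} The spaces $N^iV_j$ and $N^{i'}V_{j'}$ are orthogonal for $Q$ unless $j=j'=i+i'$. Together with (1), this shows that $V_j$ is self-dual of weight $n-j$. Let $f\in F_kV_j$ satisfy $Q_j(f,e^\lambda F_{k-1}V_j)=0$. For $f'\in F_{k-1-i}V_{j'}$ and $i\leq j'$, the number $q(f,N^if')$ is zero if $j'\neq j$, and equals $Q_j(f,e^\lambda f')/(j-i)!=0$ if $j'=j$. By (1), $f\in H_k$. Hence
\[
(-1)^kQ_j(f,e^\lambda f)=j!\,(-1)^kq(f,f)>0\qquad\text{if }f\neq0.
\]
So every $\lambda\in\mc K_0$ polarizes $V_j$. As $\mc K_0$ is a cone, this proves (2). Statement (3) follows from (1) and Lemma~\ref{lem: splitting}.
\end{proof}

\begin{corollary}\label{cor: Lefschetz}
Let $L$ be ample on a self-dual filtered space of weight $n$, and let $k\leq n/2$. Then $L^{n-2k}\colon\gr_k^FV\to\gr_{n-k}^FV$ is bijective, and $(-1)^kQ(\cdot,L^{n-2k}\cdot)$ is positive definite on the kernel of $L^{n-2k+1}$ in $\gr_k^FV$.
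\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop: decomposition} with $\mf l=0$ and $\eta=L$. Then $Q_j$ itself polarizes $V_j$, so $F_kV_j$ and its orthogonal complement $F_{n-j-1-k}V_j$ meet in $0$. Since they are nested, one of them is zero. So the filtration of $V_j$ jumps only at $k=(n-j)/2$. By (1), the filtration of $\gr_i^UV$ jumps only at $(n+i)/2$, which forces $F_k=U_{2k-n}$. The assertions are now (1) and (2).
\end{proof}

\section{The Hodge theory of $\mc N$}

We prove Theorem~\ref{thm: main} in two steps. First we find a cone of ample operators on every tower. Then we degenerate to the dominant weights and lift the result to $\mc N$.

\subsection{Ample operators on towers}
Let $T$ be a tower with $n=m+l$ letters. Put $V=T_\gamma/(z-1)$, let $F_k$ be the image of the part of $T_\gamma$ of degree $2k$, and let $Q$ be the induced form. Then $(V,Q,F)$ is self-dual of weight $n$, and $T_\gamma$ is its Rees module $\bigoplus_kF_kz^k$. Linear forms in the slots act by commuting admissible operators.

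Let $\mc K(T)$ be the set of operators $\lambda_0+\dots+\lambda_n$, where $\lambda_i$ is a linear form acting in slot $i$. Here $\lambda_0$ is arbitrary, $\lambda_1,\dots,\lambda_m$ are dominant for $W_K$, and the others are dominant for $W$. This is an open convex cone in the space of all such sums.

\begin{theorem}\label{thm: ample}
Every element of $\mc K(T)$ is ample.
\end{theorem}

\begin{proof}
We use induction on $n$. The case $n=0$ is clear.

\emph{One element is ample.} Write $T=T^-\otimes_{A^s}A$ as in Section~\ref{sec: towers}, and let $(V^-,Q^-,F)$ be the space attached to $T^-$. The root $\alpha\in A$ of $s$ acts invertibly on $V^-$, since its eigenvalues are non-zero multiples of values of roots of $W$ at $\gamma$. The map $f\otimes g\mapsto(fg,f\,s(g))$ identifies $V$ with $V^-\oplus V^-$. It carries the filtration to the filtration $F'$ of Proposition~\ref{prop: line bundle}, and the quadratic form to
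\[
Q^-(f_+,\alpha^{-1}f_+)-Q^-(f_-,\alpha^{-1}f_-).
\]
Take $L^-\in\mc K(T^-)$ and a dominant $\lambda_n$. Then $L=L^-+\lambda_n$ acts on the two copies by $L^-+\lambda_n$ and $L^-+s\lambda_n$, which differ by a positive multiple of $\alpha$. If $\lambda_n$ is small, the segment joining them lies in the open cone $\mc K(T^-)$, and so do its positive multiples. By induction and Proposition~\ref{prop: line bundle}, $L$ is ample.

\emph{Behaviour for large $t$.} By Corollary~\ref{cor: cellular}(1), $V$ is a direct sum of spaces $V^\sigma$ of dimension at most one. They are distinct joint eigenspaces for the slots, because $\gamma$ has trivial stabilizer, and so they are orthogonal. An operator $L\in\mc K(T)$ acts on $V^\sigma$, for $\sigma=(w_1,\dots,w_n)$, by
\[
L(\sigma)=\lambda_0(\gamma)+\sum_i(w_i\lambda_i)(\gamma).
\]
By \eqref{eq: monotone} for $W$ and for $W_K$, this is a strictly decreasing function of $\sigma$.

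Condition (C1) for $u=1$ gives a basis $(b_i)$ of $V$, adapted to $F$, with distinct labels $\sigma_i$. The vector $b_i$ has components only at labels $\sigma\geq\sigma_i$, and its component at $\sigma_i$ is non-zero. If $\sigma\geq\sigma_i$ and $\sigma\geq\sigma_j$, then $2L(\sigma)\leq L(\sigma_i)+L(\sigma_j)$, with equality only if $\sigma=\sigma_i=\sigma_j$. Therefore the matrix
\[
\Bigl(e^{-t(L(\sigma_i)+L(\sigma_j))/2}\,Q_{tL}(b_i,b_j)\Bigr)_{i,j}
\]
converges to an invertible diagonal matrix as $t\to\infty$, locally uniformly in $L$. So its principal minors are non-zero for large $t$. This is the hypothesis of Proposition~\ref{prop: deformation}, which completes the induction.
\end{proof}

\begin{corollary}\label{cor: tower splits}
The bimodule $T_\gamma$ is a direct sum of shifts of polarized bimodules.
\end{corollary}

\begin{proof}
Let $\mf l$ be the image of $\mf h^*$ under the right action on $V$, let $\mc K_0$ be the image of the dominant cone, and take $\eta\in\mc K(T)$. Then $\lambda+t\eta\in\mc K(T)$ for $\lambda\in\mc K_0$ and $t>0$. This is clear if $l>0$, and follows from Lemma~\ref{lem: chambers}(1) if $l=0$. By Theorem~\ref{thm: ample}, Proposition~\ref{prop: decomposition} applies. Taking Rees modules, we see that $T_\gamma$ is a direct sum of shifts of the Rees modules of the $V_j$. By Corollary~\ref{cor: Lefschetz}, the Rees module of $V_j$, shifted by $n-j$, is polarized by $\pm Q_j$.
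\end{proof}

\subsection{Proof of Theorem~\ref{thm: main}}
Let $M\in\mc N$ be indecomposable. By Lemma~\ref{lem: summand}, $M_\gamma=\R[z]\otimes_P(P\otimes_{P^K}M)$ is a summand of a shift of some $T_\gamma$. It is indecomposable by Corollary~\ref{cor: specialization}. By Corollary~\ref{cor: tower splits}, Krull--Schmidt and Lemma~\ref{lem: polarized}(3), we can shift $M$ so that $M_\gamma$ is polarized.

Since $(\DD M)_\gamma$ is the $\R[z]$-dual of $M_\gamma$, we have $(\DD M)_\gamma\simeq M_\gamma$. Corollary~\ref{cor: specialization} gives $\DD M\simeq M$. No other shift is self-dual, as one sees from graded ranks. This proves (1), and shows that $M_\gamma$ is polarized for all $M\in\mc B$.

Let $M,M'\in\mc B$. By Lemma~\ref{lem: polarized}(1) and Theorem~\ref{thm: hom}, the free module $\Hom^\bullet(M,M')$ is generated in degrees $\geq0$. Consequently
\begin{equation}\label{eq: degree zero}
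\Hom^0(M,M')=\Hom^0(M_\gamma,M'_\gamma).
\end{equation}
If $f$ is a non-zero element of this space, then $f^*f$ is not nilpotent, by Lemma~\ref{lem: polarized}(2). The finite-dimensional algebra $\End^0(M_\gamma)$ is local, so $f^*f$ is invertible. Thus $f$ is a split injection into an indecomposable object, and hence an isomorphism. By \eqref{eq: degree zero} its inverse also lifts to $\mc N$. This proves (2).

Finally, apply \eqref{eq: degree zero} with $M'=\DD M$. The polarizing form on $M_\gamma$ lifts uniquely to a form on $M$ for which the right action is self-adjoint. The lift is symmetric by uniqueness, and perfect by (2). Since $\overline M=M_\gamma/zM_\gamma$, this proves (3). \qed

\section{The Hecke module}

By Soergel's categorification theorem \cite{Soe}, $[\mc N]_\oplus$ is a right $\mathbf H$-module, in which $v$ acts by $(1)$ and $b_s$ by $-\otimes_RB_s$. We abbreviate $M\otimes_RB_s$ to $MB_s$.

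\subsection{The $W$-graph}

\begin{proof}[Proof of Theorem~\ref{thm: W-graph}]
Duality gives $\Hom^1(M,M')\simeq\Hom^1(M',M)$, so $\mu$ is symmetric.

For $M\in\mc B$, the object $MB_s$ is self-dual through the form $\langle a\otimes g,a'\otimes g'\rangle=\langle a,a'\partial_s(gg')\rangle$. So $M'(j)$ and $M'(-j)$ occur in it equally often, for every $M'\in\mc B$. Let $d\geq0$ be the largest shift that occurs, say on $M'$. Then $\Hom^{-d}(M,M'B_s)=\Hom^{-d}(MB_s,M')\neq0$. By Theorem~\ref{thm: main}(2), $M'B_s$ has a summand $M''(e)$ with $M''\in\mc B$ and $e\geq d$, where $M''=M$ if $e=d$. Then $M''(d+e)$ is a summand of $MB_sB_s\simeq MB_s(1)\oplus MB_s(-1)$. Hence $d\leq e\leq1$.

Suppose that $d=1$. Then $M'(1)\oplus M'(-1)$ is a summand of $MB_s$, and $M(1)\oplus M(-1)$ is a summand of $M'B_s$. Tensoring with $B_s$ doubles ranks, so in both cases the summand is everything. The relation $b_s^2=(v+v^{-1})b_s$ now gives $M'\simeq M$. So $s$ is a descent of $M$.

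Suppose that $d=0$. Then $MB_s$ is a sum of unshifted elements $M'\in\mc B$. Since $MB_sB_s$ has no unshifted summand, $s$ is a descent of each of these $M'$. For any $M'\in\mc B$ with descent $s$, the multiplicity of $M'$ times $d_{M'}$ is
\[
\dim\Hom^0(MB_s,M')=\dim\Hom^0(M,M'(1)\oplus M'(-1))=\mu(M,M').\qedhere
\]
\end{proof}

\subsection{The submodule generated by standard bimodules}
Define a $\Z[v^{\pm1}]$-bilinear form on $[\mc N]_\oplus$ by $([M],[M'])=\grk\Hom^\bullet(M,\DD M')$. By Theorem~\ref{thm: main}, the basis $\mc B$ is almost orthogonal:
\begin{equation}\label{eq: orthogonal}
([M],[M'])\in\delta_{M,M'}\,d_M+v\Z_{\geq0}[v]\qquad(M,M'\in\mc B).
\end{equation}

\begin{corollary}\label{cor: presentation}
Give the free module $\bigoplus_{x\in\mc X^+}m_x\mathbf H$ the bilinear form for which $(m_xb_{\ul s},m_yb_{\ul s'})$ is the right side of \eqref{eq: hom}. Its quotient by the radical is isomorphic to the submodule of $[\mc N]_\oplus$ generated by the standard bimodules.
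\end{corollary}

\begin{proof}
The map $m_xb_{\ul s}\mapsto[E(x,\ul s)]$ preserves the forms, by Theorem~\ref{thm: hom}. By \eqref{eq: orthogonal}, the pairing of a non-zero element of $[\mc N]_\oplus$ with itself has positive lowest coefficient. So the kernel of the map is the radical.
\end{proof}

\begin{example}[A dihedral analogue of $SL_3(\R)$]\label{ex: dihedral}
Let $W$ be dihedral of order $2m$, with $m\geq3$, acting on the plane. Let $\mf a$ be the line bisecting $C$, which is the fixed line of the diagram involution, and let $W_K=\{1,w_0\}$. Then $\mc X^+=\{1\}$. Let $B_w$ be the indecomposable Soergel bimodule with Kazhdan--Lusztig class $b_w=\sum_{y\leq w}v^{\ell(w)-\ell(y)}\delta_y$, and put $E_w=P_1(1)\otimes_RB_w$. Formula \eqref{eq: hom} reads
\[
([E_w],[E_{w'}])=(1+v^2)\bigl(c_1(b)+v^{m-2}c_{w_0}(b)\bigr),\qquad b=b_{w'}b_{w^{-1}}.
\]
Here $c_1(b)\in\delta_{w,w'}+v\Z[v]$. The exponents in $c_{w_0}(b)$ are at least $m-\ell(w)-\ell(w')$, and when $\ell(w)=\ell(w')=m-1$ this exponent occurs with coefficient $1$. So for $w,w'\neq w_0$ the pairing is a polynomial with constant term $\delta_{w,w'}$, except that $1$ is added when both elements have length $m-1$.

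By \eqref{eq: orthogonal}, the $2m-3$ objects $E_w$ with $\ell(w)\leq m-2$ are distinct elements of $\mc B$. The two objects with $\ell(w)=m-1$ are $X\oplus Y$ and $X\oplus Y'$, for three further elements of $\mc B$. Finally $E_{w_0}\simeq X_0(1)\oplus X_0(-1)$, where $X_0=P^K\otimes_{R^W}R(m)$ is cyclic and hence indecomposable. The pairing of $E_{w_0}$ with either object of length $m-1$ has lowest term $v^{-1}$, so $X_0\simeq X$.

Hence $|\mc B|=2m$. For $m=3$ this is the number of irreducible representations in the trivial block of $SL_3(\R)$. For $m=5$ and $m\geq7$ there is no underlying algebraic group.
\end{example}

\appendix
\section{Splitting a filtration}

We record the form of Deligne's argument \cite{Del} used in Proposition~\ref{prop: decomposition}. A filtered $\mf l$-module is a finite-dimensional $\mf l$-module with a filtration $F$ such that $\mf lF_k\subseteq F_{k+1}$. Submodules and quotients carry the induced filtrations.

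\begin{applemma}\label{lem: splitting}
Let $V$ be a filtered $\mf l$-module, and $U$ a finite increasing filtration of $V$ by submodules. Let $\eta$ be an $\mf l$-linear operator with $\eta F_k\subseteq F_{k+1}$ and $\eta U_j\subseteq U_{j+2}$. Suppose that $\eta^j$ induces bijections $F_k\gr^U_{-j}V\to F_{k+j}\gr_j^UV$ for all $j\geq0$ and all $k$. Then $V\simeq\gr^UV$ as filtered $\mf l$-modules.
\end{applemma}

\begin{proof}
Let $j$ be maximal with $\gr_j^UV\neq0$. We may assume that $j>0$. Let $i\colon U_{-j}\to V$ be the inclusion and $p\colon V\to\gr_j^UV$ the projection. The composite $p\eta^ji$ is an isomorphism of filtered modules up to shift, so $i$ has a retraction and $p$ has a section. Hence
\[
V\simeq\gr_{-j}^UV\oplus V'\oplus\gr_j^UV,\qquad V'=U_{j-1}/U_{-j},
\]
compatibly with both filtrations. The component $\eta'\colon V'\to V'$ of $\eta$ induces the same maps as $\eta$ between the graded pieces of $V'$. So $V'$ satisfies the hypotheses, and we conclude by induction on $j$.
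\end{proof}

\end{document}
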